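\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\Sw}{\mathcal S_{\mathrm{weak}}}
\newcommand{\SB}{\mathcal S_{\mathrm{BV},M}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\eps}{\varepsilon}

\title{Isentropic gas dynamics is weak-BV stable without smallness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider one-dimensional isentropic gas dynamics, for any pressure law with $p'<0<p''$. Let $V$ be an entropy solution which avoids the vacuum and has bounded total variation, of any size. We prove that $V$ is unique, and depends continuously on its data in $L^2$, among all bounded non-vacuum entropy solutions with strong traces. No BV assumption is made on the competitors. The modulus of continuity is valid for as long as $V$ exists, and it depends on $V$ only through bounds on its range and total variation. For short times we obtain the H\"older exponent $1/2$. Weak-BV stability of general BV solutions was previously known for small variation and for the isothermal gas. Our result applies in particular to the global large-data solutions of Nishida and Smoller. The proof starts from an idea of Chen, Faile and Krupa: entropy dissipation controls the artificial shifts of the $L^2$ theory, so that they can be removed by an $L^1$ estimate. We carry this out without a Lipschitz semigroup.
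\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study isentropic gas dynamics in Lagrangian coordinates,
\begin{equation}\label{sys}
v_t-u_x=0,\qquad u_t+p(v)_x=0,\qquad U(0,\cdot)=U^0 .
\end{equation}
Here $U=(v,u)$ consists of the specific volume $v>0$ and the velocity $u$. The pressure is smooth and satisfies
\[
p'<0<p''.
\]
The main example is $p(v)=v^{-\gamma}$, $\gamma\ge1$. Away from the vacuum, \eqref{sys} is equivalent to the Eulerian formulation \cite{Wa}. We use one entropy pair, the energy $\eta=u^2/2-\int^v p$ and its flux $q=up$.

Fix $T\in(0,\infty]$ and a compact rectangle $\K\subset(0,\infty)\times\R$ of any size. An \emph{entropy solution} is a weak solution $U\colon[0,T)\times\R\to\K$ of \eqref{sys} such that
\[
\iint \big(\eta(U)\varphi_t+q(U)\varphi_x\big)\,dx\,dt+\int\eta(U^0)\varphi(0,x)\,dx\ge0
\]
for all nonnegative $\varphi\in C_c^\infty([0,T)\times\R)$. We always take the representative which is weak-$*$ continuous in time.

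For data of small total variation, the theory is complete. Solutions exist \cite{Gl}, form an $L^1$-Lipschitz semigroup \cite{BLY,Br}, and are unique in that class \cite{BDL}. They are also stable among much rougher solutions \cite{CKV,CFK}. For large variation, global solutions were constructed by Nishida \cite{Ni} when $\gamma=1$, and by Nishida and Smoller \cite{NS} when $(\gamma-1)\TV(U^0)$ is small. For $\gamma=1$, continuous dependence was proved by Colombo and Risebro \cite{CR}, using the special geometry of the isothermal shock curves. For $\gamma>1$, the available well-posedness results for general large BV data are local in time \cite{BC,Lew}.

The rough solutions we consider have the following property.

\begin{definition}[Strong Trace Property \cite{LV}]
A bounded function $U$ has \emph{strong traces} if, for each Lipschitz curve $h$, there are bounded functions $U_\pm(t)$ such that for all $T'<T$
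\[
\lim_{n\to\infty}\int_0^{T'}\operatorname*{ess\,sup}_{0<y<1/n}|U(t,h(t)\pm y)-U_\pm(t)|\,dt=0 .
\]
\end{definition}

Equivalently, for a.e.\ $t$ the function $U(t,\cdot)$ has essential one-sided limits at $h(t)$. We define
\begin{align*}
\Sw&:=\{\text{entropy solutions with strong traces}\},\\
\SB&:=\{\text{entropy solutions with }\TV(V(t))\le M\text{ for all }t<T\}\subset\Sw .
\end{align*}
The question we answer is the following.

\medskip
\noindent\textbf{(Problem Large BV)} \emph{For a general pressure law and arbitrary $M$, is a solution in $\SB$ determined by its initial data, and stable under perturbations of these data, throughout its lifespan and within the class $\Sw$?}
\medskip

\begin{theorem}[Main theorem -- weak-BV stability without smallness]\label{main}
There is a speed $L>0$, depending only on $p$ and $\K$, such that the following holds for all $M,R>0$, all $U\in\Sw$ and all $V\in\SB$.
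\begin{enumerate}
\item[(i)] For every $t<T$ with $t\le R$,
\begin{equation}\label{modulus}
\frac1R\|U(t)-V(t)\|_{L^2(-R,R)}^2\le\omega_M\Big(\frac1R\|U^0-V^0\|^2_{L^2(-R-Lt,R+Lt)}\Big).
\end{equation}
The nondecreasing function $\omega_M$ depends only on $p$, $\K$ and $M$, and $\omega_M(0)=\omega_M(0+)=0$. In particular, $U^0=V^0$ implies $U=V$ on $[0,T)$.
\item[(ii)] There are $\tau,K>0$, depending only on $p$, $\K$ and $V^0$, such that for $t<\min(\tau,T)$,
\begin{equation}\label{holder}
\|U(t)-V(t)\|_{L^1(-R,R)}\le K\sqrt{R+Lt}\;\|U^0-V^0\|_{L^2(-R-Lt,R+Lt)} .
\end{equation}
If $V^0$ is a small BV perturbation of a Riemann datum of any amplitude, in the sense of \eqref{close} below, then one can take $\tau=\infty$.
\end{enumerate}
\end{theorem}

Some remarks on the statement:
\begin{itemize}
\item Nothing is assumed about how $V$ was constructed, about its wave pattern, or about the number of collisions between its large shocks.
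\item Since the solutions are bounded, \eqref{holder} gives H\"older stability in $L^2$ with exponent $1/2$. This exponent is optimal, as observed in \cite{CFK}: two shocks whose speeds differ by $\epsilon$ are at $L^2$ distance of order $\sqrt{\epsilon t}$.
\item The modulus $\omega_M$ comes from a compactness argument. We do not claim that it is a power.
\item We keep the Strong Trace Property. Krupa \cite{Kr26} showed that it cannot be dropped for a certain nonconvex pressure. Talamini \cite{Ta} obtained weaker traces for solutions which dissipate all convex entropies.
\end{itemize}

\subsection{Consequences for large data}
The theorem of Nishida and Smoller \cite{NS} concerns the set $\mathcal D$ of all data with values in a given compact set of non-vacuum states and with total variation below a given bound. If $\gamma>1$ is close enough to $1$, the Glimm scheme produces a global entropy solution for each datum in $\mathcal D$. These solutions lie in $\SB$ with $T=\infty$, for some $\K$ and $M$. Theorem \ref{main}(i) therefore gives:

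\begin{corollary}
The Nishida--Smoller solutions are unique in $\Sw$. They do not depend on the sampling sequence or on the subsequence used to construct them. On $\mathcal D$, the map from data to solutions is uniformly continuous from $L^2_{\rm loc}$ to $C([0,\infty);L^2_{\rm loc})$.
\end{corollary}

We do not decide whether the variation of a solution can blow up. We do show that the answer is the same for all solutions with given data.

\begin{corollary}[The BV lifespan]\label{life}
Let $U\in\Sw$ and $U^0\in BV(\R)$. Let $T^*$ be the supremum of the times $t<T$ such that $\sup_{t'\le t}\TV(U(t'))<\infty$. Then $T^*>0$, and every solution in $\Sw$ with data $U^0$ equals $U$ on $[0,T^*)$. If $T^*<T$, then $\TV(U(t))\to\infty$ as $t\uparrow T^*$.
\end{corollary}

\subsection{Idea of the proof and comparison with previous works}
Uniqueness for arbitrarily large data is an old question; see the introduction of \cite{LT}. Bressan and Colombo \cite{BC}, Lewicka and Trivisa \cite{LT}, and Lewicka \cite{Lew} constructed Lipschitz flows near stable Riemann solutions of large amplitude. This yields local well-posedness for large BV data, within classes of BV solutions having additional local structure.

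The relative entropy method \cite{Da,Di} allows competitors without BV bounds. Shocks are stable in a weighted $L^2$ norm up to an artificial shift \cite{Le,LV,KV,Kr19,GKV}. Chen, Krupa and Vasseur \cite{CKV} inserted these shifts into front tracking and proved weak-BV stability for small variation. Cheng \cite{Ch} treated the isothermal gas with large variation. The more recent extensions \cite{CFK2,ChFK,KMOV} concern reference solutions of small amplitude.

Our starting point is the idea of Chen, Faile and Krupa \cite{CFK}. A shock of strength $\beta$ and Rankine--Hugoniot speed $\sigma$, moved along a shift $h$, dissipates relative entropy at the rate $\beta(\dot h-\sigma)^2$. The same shift costs $\beta|\dot h-\sigma|$ in $L^1$. By Cauchy--Schwarz, an $L^1$ stability theory can then remove all the shifts.

For large data, \cite{CFK} relies on the isothermal semigroup of \cite{CR}. No such semigroup is known for a general gas. Moreover, front tracking with incorrect speeds can lose its BV bound \cite{BCZ}, so we cannot expect to run the shifted scheme globally. Our proof has three parts.

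\begin{itemize}
\item \textbf{An $L^1$ estimate for shifted fronts near large waves.} We compare two shifted approximations directly, near an arbitrary Riemann solution (Lemma \ref{L1}). The functional is of the type introduced in \cite{BLY} and adapted to large waves in \cite{LT,Lew}, and we decompose along the averaged matrix as in \cite{HL}. Large rarefactions are the obstacle, because weights which count their fronts are no longer close to constant. We do not count these fronts. Instead we add to the functional a multiple of the symmetrized relative entropy, which they dissipate.
\item \textbf{Shifts for shocks of any size.} For \eqref{sys}, completing a square eliminates the velocity from the dissipation. This gives short proofs of the shock estimates of \cite{CFK,Kr19}, with a shift that depends only on the pressure.
\item \textbf{Continuation.} The local estimate can be restarted at any time, but the time steps may accumulate. A crude estimate, linear in $M$, carries us across accumulation times. Scaling and compactness then make the modulus uniform.
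\end{itemize}

\subsection{Plan for the paper}
Section \ref{s:pre} collects basic facts, and Section \ref{s:diss} states the dissipation estimates. Section \ref{s:ft} constructs the shifted approximations and proves the $L^1$ estimate. Section \ref{s:a} contains the weighted $L^2$ estimate. Theorem \ref{main} is proved in Section \ref{s:main} and Corollary \ref{life} in Section \ref{s:cor}. The dissipation estimates are proved in Section \ref{s:proofdiss}.

\subsection{Notation}
The constant $C$ may change from line to line. It depends on $p$ and $\K$, and in Sections \ref{s:ft} and \ref{s:a} also on a fixed Riemann datum. It never depends on the small parameters $\delta$ and $\nu$. We write $f\sim g$ if $f/C\le g\le Cf$. The jump $[f]=f^+-f^-$ is the right value minus the left value. Given an initial time $t_0$ and a bounded interval $I=(x_1,x_2)$, we put
\[
I_t=\big(x_1+L(t-t_0),\,x_2-L(t-t_0)\big).
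\]

\section{Assumptions and preliminaries}\label{s:pre}

We use the pressure as a coordinate in place of $v$. The sound speed $c=\sqrt{-p'(v)}$ is an increasing function of $p$, and $w:=c^{-2}=-dv/dp$ satisfies $w'<0$. Define $z$ by $dz=dp/c$, and set
\[
\bar c(p,\tilde p)^{-2}=\frac1{p-\tilde p}\int_{\tilde p}^pw,\qquad H(p,\tilde p)=\frac{p-\tilde p}{\bar c(p,\tilde p)} .
\]
The function $\bar c$ is smooth and symmetric, its partial derivatives are positive, and $\bar c(p,p)=c(p)$. From $H^2=-(p-\tilde p)(v-\tilde v)=\int_{\tilde z}^z c\,\int_{\tilde z}^z c^{-1}$ we get
\begin{equation}\label{H}
c(p)\,\partial_pH=\frac12\Big(\frac{c(p)}{\bar c}+\frac{\bar c}{c(p)}\Big)\ge1,\qquad H=z-\tilde z+O(|z-\tilde z|^3).
\end{equation}

All solutions take values in $\K$, so we may modify the pressure for very small and very large $v$. We keep $p'<0<p''$ and make $c$ proportional to $1/v$ near $0$ and near $\infty$. Then $z$ ranges over all of $\R$, and every Riemann problem is solvable (Section \ref{s:RP}).

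Let $\K'$ be a compact rectangle whose interior contains the ranges of all Riemann solutions with data in $\K$. Fix a compact interval containing the pressures of $\K'$ in its interior. Let $c_*$ and $c^*$ be the minimum and maximum of $c$ on this interval, and put $L=3c^*$.

The reflection $(x,u)\mapsto(-x,-u)$ exchanges the two characteristic families. We often treat only the first family.

\subsection{Method of relative entropy}
For a constant state $b$, the relative entropy and its flux are
\[
\eta(U|b)=\tfrac12(u-u_b)^2+\int_{p_b}^p(\pi-p_b)w(\pi)\,d\pi\sim|U-b|^2,\qquad q(U;b)=(u-u_b)(p-p_b).
\]
They satisfy $|q(U;b)|\le c^*\eta(U|b)$. Every entropy solution satisfies $\eta(U|b)_t+q(U;b)_x\le0$. The flux through a curve of speed $-s$ is
\[
G_s(U;b)=q(U;b)+s\,\eta(U|b).
\]

We will restart our estimates at arbitrary times, and we handle this as in \cite[Lemma 2.5]{KrV}. For a test function $\varphi\ge0$, the function $\int\eta(U(t))\varphi-\int_0^t\int q(U)\varphi'$ agrees a.e.\ with a nonincreasing function. Hence the weak-$*$ limit
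\[
\eta^*(t)=\lim_{r\downarrow0}\frac1r\int_t^{t+r}\eta(U(t'))\,dt'
\]
exists for every $t<T$. By convexity, $\eta^*(t)\ge\eta(U(t))$. Equality holds at $t=0$, and whenever $U$ is right-continuous in $L^1_{\rm loc}$ at $t$. Put
\[
\eta^*(t|b)=\eta(U(t)|b)+\eta^*(t)-\eta(U(t)).
\]
This function of $x$ is bounded, is Lipschitz in $b$, and dominates $|U(t)-b|^2/C$.

Let $b(t,x)\in\K'$ and $a(t,x)>0$ be constant between finitely many ordered Lipschitz curves $h_\alpha$, with speeds $\dot h_\alpha=-s_\alpha$ and $|s_\alpha|<L$. Integrate the relative entropy inequality between consecutive curves and use the strong traces. The lateral boundaries of $I_t$ contribute a nonpositive amount because $L>c^*$. For $t_1<t_2$ this gives
\begin{equation}\label{balance}
\int_{I_{t_2}}a\,\eta^*(t_2|b)\le\int_{I_{t_1}}a\,\eta^*(t_1|b)+\int_{t_1}^{t_2}\sum_{h_\alpha(t)\in I_t}\Big(a^+G_{s_\alpha}(U_+;b^+)-a^-G_{s_\alpha}(U_-;b^-)\Big)dt .
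\end{equation}

\subsection{Dissipation at a shock}
Along a Lipschitz curve with speed $-s$, the traces of $U\in\Sw$ satisfy the jump conditions for a.e.\ $t$ (see \cite{LV}):
\begin{equation}\label{RH}
[u]=s[v],\qquad [p]=-s[u],\qquad G_s(U_+;b)\le G_s(U_-;b).
\end{equation}
If $s>0$, then either $U_-=U_+$, or $(U_-,U_+)$ is a $1$-shock. In the second case $p_-<p_+$ and $s=\bar c(p_-,p_+)$.

\section{Quantitative dissipation estimates}\label{s:diss}

Let $(U_L,U_R)$ be a $1$-shock with states in $\K'$. Put $\eps=p_R-p_L>0$ and $s_0=\bar c(p_L,p_R)$. Given $\lambda>0$, a solution $U\in\Sw$ and a curve $h$ with $s=-\dot h$, define
\[
D=G_s(U_+;U_R)-(1+\lambda)G_s(U_-;U_L).
\]
A \emph{shift} starting at $(t_1,x_1)$ is a Lipschitz function $h$ on $[t_1,T)$ with $h(t_1)=x_1$ and $c_*\le-\dot h\le2c^*$.

\begin{proposition}[Small shocks]\label{small}
There are $\ell_0,\kappa>0$ with the following property. Suppose that $\lambda\le1/20$ and $\ell:=\eps/\lambda\le\ell_0$. For every $U\in\Sw$ and every starting point, there is a shift along which
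\[
D\le-\kappa\,\ell\,\eps\,(s-s_0)^2\quad\text{for a.e.\ }t.
\]
\end{proposition}

\begin{proposition}[Large shocks]\label{large}
For each $\eps_0>0$ there are $\lambda_*,\kappa>0$ with the following property. Suppose that $\eps\ge\eps_0$ and $\lambda=\lambda_*$. For every $U\in\Sw$ and every starting point, there is a shift along which
\[
D\le-\kappa(s-s_0)^2\quad\text{for a.e.\ }t.
\]
\end{proposition}

\begin{proposition}[Rarefaction fronts]\label{rar}
Let $U_L,U_R\in\K'$ be joined by a $1$-rarefaction, and let $s=\bar c(p_L,p_R)$. Along any line of speed $-s$, every $U\in\Sw$ satisfies
\[
G_s(U_+;U_R)-G_s(U_-;U_L)\le C|p_L-p_R|^3\quad\text{for a.e.\ }t.
\]
\end{proposition}

These are versions for \eqref{sys} of estimates in \cite{CFK,Kr19,CKV}. We prove them in Section \ref{s:proofdiss}.

\section{The front tracking algorithm}\label{s:ft}

\subsection{The Riemann problem}\label{s:RP}
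We say that the left side of a $1$-wave and the right side of a $2$-wave lie \emph{ahead} of the wave. The \emph{strength} of a wave is $\beta=z_{\rm behind}-z_{\rm ahead}$. It is positive for shocks and negative for rarefactions. In both families,
\[
u_{\rm left}-u_{\rm right}=\phi(z_{\rm ahead},\beta),\qquad
\phi=\begin{cases}\beta,&\beta\le0,\\ H(p_{\rm behind},p_{\rm ahead}),&\beta\ge0.\end{cases}
\]
The middle state of the Riemann problem $(U_l,U_r)$ is determined by
\begin{equation}\label{RP}
u_l-u_r=\phi(z_l,z_m-z_l)+\phi(z_r,z_m-z_r).
\end{equation}
By \eqref{H}, the right side has slope at least $2$ in $z_m$. So there is a unique solution, and it is locally Lipschitz in the data.

Two waves are \emph{approaching} if the left one is a $2$-wave and the right one is a $1$-wave, or if they belong to the same family and at least one is a shock.

\begin{lemma}\label{inter}
The following holds for waves with states in $\K'$.
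\begin{enumerate}
\item[(a)] Let two small approaching waves of strengths $\beta',\beta''$ interact. In each family, the outgoing strength differs from the sum of the incoming strengths by at most $C|\beta'\beta''|(|\beta'|+|\beta''|)$.
\item[(b)] Let a sufficiently small wave of strength $\beta$ hit a $1$-shock of strength bounded below. The strength of the shock changes by $O(|\beta|)$, and the outgoing $2$-wave has strength $\beta_2=O(|\beta|)$. If the small wave comes from the right, then $|\beta_2|\le\mu|\beta|$ for a constant $\mu<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\phi_0=\phi-\beta$ is $C^2$ and vanishes for $\beta\le0$. It satisfies $|\partial_z\phi_0|\le C|\beta|^3$ and $|\partial_\beta^2\phi_0|\le C|\beta|$. It suffices to insert the expected value of $z_m$ into \eqref{RP} and to bound the residual. For waves of different families, separated by the state $z_0$, the residual is
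\[
\phi_0(z_0+\beta'',\beta')-\phi_0(z_0,\beta')+\phi_0(z_0+\beta',\beta'')-\phi_0(z_0,\beta'').
\]
For two $1$-waves it is $\phi_0(z_l,\beta'+\beta'')-\phi_0(z_l,\beta')-\phi_0(z_l+\beta',\beta'')$. Both expressions obey the stated bound.

(b) The first claims follow from the Lipschitz continuity of the solver. A wave arriving from the right is a $1$-wave. If the shock has strength $\beta_0$, then \eqref{RP} becomes
\[
\phi(z_l,\beta_0)+\phi(z_l+\beta_0,\beta)=\phi(z_l,\beta_0+\beta+\beta_2)+\phi(z_r,\beta_2).
\]
Put $\phi'=\partial_\beta\phi(z_l,\beta_0)\in[1,C]$. Linearizing gives $\beta_2=-\frac{\phi'-1}{\phi'+1}\beta+O(\beta^2)$.
\end{proof}

\subsection{The shifted approximate solution}
Fix $U_l,U_r\in\K$. Let $U_m$ be the middle state of their Riemann solution, and let $\beta_1^*,\beta_2^*$ be the strengths of its waves. A function $\bar U$ is \emph{$\delta$-close} to $(U_l,U_r)$ if
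\begin{equation}\label{close}
|\bar U(0-)-U_l|+|\bar U(0+)-U_r|+\TV(\bar U;\R\setminus\{0\})\le\delta .
\end{equation}
The number $\delta>0$ will be small, depending on $p$, $\K$, $U_l$ and $U_r$. Fix such a $\bar U$, a time $t_0<T$, a solution $U\in\Sw$, and $0<\nu\le\delta$. We construct a piecewise constant function $\psi$ on $[t_0,T)\times\R$, which we say \emph{follows} $U$.

\smallskip
\noindent\emph{Initial fronts.} Approximate $\bar U$ uniformly within $\nu$ by a step function satisfying \eqref{close}. Solve the Riemann problem at each jump, and cut each rarefaction into fronts with $|\beta|\le\nu$. If $\beta_i^*\ne0$, the $i$-fronts issuing from $x=0$ are called \emph{primary}. All other fronts are \emph{secondary}. A primary shock is called \emph{strong}, and every other front is \emph{weak}.

Move each front by at most $\nu$, preserving the order, so that the positions are distinct, the primary $1$-fronts lie in $x<0$, and the primary $2$-fronts lie in $x>0$. This configuration does not depend on $U$.

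\smallskip
\noindent\emph{Motion.} Let $\sigma_\alpha=\mp\bar c(p_\alpha^-,p_\alpha^+)$, with the minus sign for the first family. A rarefaction front moves with speed $\sigma_\alpha$. A strong shock moves along the shift of Proposition \ref{large}, where $\eps_0$ is half the smallest pressure jump of a shock in the Riemann solution. A secondary shock of strength $\beta$ moves along the shift of Proposition \ref{small}, with
\begin{equation}\label{Lambda}
\lambda=e^{\Lambda\beta}-1,\qquad\Lambda=c^*/\ell_0 .
\end{equation}
Since $c_*\beta\le\eps\le c^*\beta$, for small $\beta$ we have $\lambda\le1/20$ and $c_*/(2\Lambda)\le\ell\le\ell_0$.

All $1$-fronts move strictly to the left and all $2$-fronts strictly to the right. Adjacent rarefaction fronts of one family move apart, because $\bar c$ is increasing. Hence only approaching fronts can meet.

\smallskip
\noindent\emph{Events.} When adjacent fronts meet, choose one such pair and replace it by the waves of its Riemann problem. Waves of zero strength are discarded. An outgoing rarefaction with $|\beta|>2\nu$ is cut into fronts with $|\beta|\le\nu$. An outgoing front is primary if an incoming front was primary, of the same family and of the same type (shock or rarefaction). Otherwise it is secondary.

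At the $k$-th event, we then move the $j$-th front from the left by $j\epsilon_k$. We take $\epsilon_k>0$ so small that no front moves by more than $2^{-k}\nu$ and no primary front reaches $x=0$. The positions are again distinct, and every gap has increased. All shifts are restarted from the new positions.

\subsection{Control on the BV norm}
In each family we consider three \emph{totals}: the sums of $|\beta|$ over the primary fronts, over the secondary shocks, and over the secondary rarefactions.

\begin{proposition}\label{BV}
If $\delta$ is small, $\psi$ is defined on $[t_0,T)$, takes values in $\K'$, and has finitely many events in bounded time intervals. Moreover:
\begin{enumerate}
\item[(a)] There is a nonincreasing function $0\le\Upsilon(t)\le C\delta$, constant between events, such that each total changes by at most $C|\Delta\Upsilon|$ at each event.
\item[(b)] The secondary totals are at most $C\delta$. The primary total of family $i$ is $|\beta_i^*|+O(\delta)$.
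\item[(c)] We have $\psi(t,0\pm)=U_m+O(\delta)$. If $\beta_1^*>0$, then $\psi=U_l+O(\delta)$ to the left of the strong $1$-shock, and $\psi=U_m+O(\delta)$ between this shock and $x=0$. The symmetric statement holds if $\beta_2^*>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: the functional.} Put $b_\alpha=B$ if the front $\alpha$ lies ahead of a strong shock, and $b_\alpha=1$ otherwise. Define
\[
\Upsilon=\sum_{\alpha\text{ secondary}}b_\alpha|\beta_\alpha|+\kappa_0Q,\qquad Q=\sum|\beta_\alpha\beta_{\alpha'}|,
\]
where $Q$ is summed over approaching pairs of weak fronts. Two primary fronts never approach, so $\Upsilon(t_0)\le C\delta$. We argue by induction on the events. Assume (b) and (c) before an event. Then the weak fronts have total strength at most $C$, and each has strength at most $C\delta$.

Suppose that a weak front of strength $\beta$ hits a strong shock. It is secondary. By Lemma \ref{inter}(b), the first sum in $\Upsilon$ decreases by at least $(B-C)|\beta|$ if the front comes from ahead, and by at least $(1-\mu)|\beta|$ if it comes from behind. Also $\Delta Q\le C|\beta|$. Choose $B$ large and then $\kappa_0$ small. We get $\Delta\Upsilon\le-|\beta|/C$, while each total changes by $O(|\beta|)$.

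Suppose that two weak fronts meet. Let $m=\min(|\beta'|,|\beta''|)$ if they are a shock and a rarefaction of the same family, and $m=0$ otherwise. By Lemma \ref{inter}(a), up to errors $C\delta|\beta'\beta''|$, the two totals containing the incoming fronts each decrease by $m$ and the others are unchanged. When $m>0$, the incoming shock is secondary. The pair itself is removed from $Q$, and the outgoing fronts do not approach each other. Therefore, for small $\delta$,
\[
\Delta\Upsilon\le-m-\kappa_0|\beta'\beta''|+C\delta|\beta'\beta''|\le-m-\tfrac12\kappa_0|\beta'\beta''| .
\]

This proves (a). Summing (a) over the events gives (b). Now compose the wave curves, starting from the state at $x=-\infty$, and recall that the primary fronts of the two families lie on opposite sides of $x=0$. This shows that $\psi$ stays within $C\delta$ of the range of the Riemann solution, and it gives (c). The induction closes.

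\textbf{Step 2: finitely many events.} Let $\Xi=\sum(|\beta_\alpha|-\nu)_+$, summed over rarefaction fronts. An event involves at most one incoming rarefaction of each family. So by (a) it increases $\Xi$ by at most $C|\Delta\Upsilon|$ before any cutting. Each cutting decreases $\Xi$ by at least $\nu$. Hence there are finitely many cuttings.

Suppose that events accumulate at a finite time. After the last cutting the number of fronts cannot increase, so it is eventually constant. From then on, each event replaces two adjacent fronts by a $1$-front followed by a $2$-front.

Number the fronts from the left. Take a maximal run $j_1,\dots,j_2$ of consecutive indices $j$ such that the pair $(j,j+1)$ interacts infinitely often. The distance between fronts $j_1$ and $j_2+1$ tends to zero. On the other hand, front $j_1$ is eventually always a $1$-front, and front $j_2+1$ is eventually always a $2$-front. Their distance is then positive and increasing, which is a contradiction.
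\end{proof}

\subsection{The $L^1$ estimate between two shifted approximations}

\begin{lemma}\label{L1}
Let $\delta$ be small. Let $\psi$ and $\tilde\psi$ start from the same configuration and follow any two solutions in $\Sw$. For every bounded interval $I$,
\[
\|\psi(t)-\tilde\psi(t)\|_{L^1(I_t)}\le C\int_{t_0}^t\sum_\alpha|\beta_\alpha|\,|\dot h_\alpha-\sigma_\alpha|\,dt'+C\nu(1+t-t_0).
\]
The sum runs over the shocks of $\psi$ and $\tilde\psi$ whose positions $h_\alpha(t')$ lie in $I_{t'}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the functional.} Write $\psi=(v,u)$, $\tilde\psi=(\tilde v,\tilde u)$, $\hat p=p-\tilde p$, $\hat u=u-\tilde u$, $\hat v=v-\tilde v$ and $\bar c=\bar c(p,\tilde p)$. Define
\[
y_1=\hat p/\bar c-\hat u,\qquad y_2=\hat p/\bar c+\hat u .
\]
Then $|y_1|+|y_2|\sim|\psi-\tilde\psi|$. We use the density and flux
\begin{align*}
\mathcal N&=W_1|y_1|+W_2|y_2|+\omega_0(y_1^2+y_2^2),\\
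\mathcal F&=\bar c\,\big(-W_1|y_1|+W_2|y_2|+\omega_0(y_2^2-y_1^2)\big),
\end{align*}
with the weights
\[
W_i=\omega_i+K_1O_i+K_2T_i+K_3(\Upsilon+\tilde\Upsilon).
\]

Put $\theta=c_*/(4c^*)$. For $x<0$, the coefficients $\omega_i$ are chosen as follows.
\begin{itemize}
\item If $\beta_1^*\le0$, then $(\omega_0,\omega_1,\omega_2)=(K_0,1,\Omega)$.
\item If $\beta_1^*>0$, then $\omega_0=0$. The pair $(\omega_1,\omega_2)$ equals $(B_1,B_1)$, $(\frac12,4)$ or $(1,1+\theta)$, according as zero, one or two of the strong $1$-shocks of $\psi$ and $\tilde\psi$ lie to the left of $x$.
\end{itemize}
For $x>0$ we use the reflected definition, with the indices $1$ and $2$ exchanged.

The terms $T_i$ and $O_i$ are sums of $|\beta|$ over \emph{secondary} fronts only.
\begin{itemize}
\item $T_1$ counts the $2$-fronts of both functions to the left of $x$. Similarly, $T_2$ counts the $1$-fronts of both functions to the right of $x$.
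\item If $y_1\ge0$, then $O_1$ counts the $1$-fronts of $\psi$ to the right of $x$ and the $1$-fronts of $\tilde\psi$ to the left of $x$. If $y_1<0$, the roles of $\psi$ and $\tilde\psi$ are exchanged. The term $O_2$ is defined by reflection.
\end{itemize}

We will choose $B_1,\Omega,K_0,K_1,K_2,K_3$ in this order. Finally we take $\delta$ so small that $0\le W_i-\omega_i\le\theta$. The construction is symmetric under reflection and under the exchange of $\psi$ and $\tilde\psi$. For fixed front positions, $\mathcal N$ and $\mathcal F$ are Lipschitz functions of the two states.

The main claim is that every front satisfies
\begin{equation}\label{claim}
\Delta_\alpha:=[\mathcal F-\sigma_\alpha\mathcal N]\le C\nu|\beta_\alpha| .
\end{equation}
By symmetry it suffices to consider a $1$-front of $\psi$.

\textbf{Step 2: identities at a front.} Let $s=\bar c(p^-,p^+)=-\sigma_\alpha$. If the front is a rarefaction, \eqref{H} lets us change $u^+$ by $O(|\beta|^3)$ so that the Rankine--Hugoniot conditions hold. This changes $\Delta_\alpha$ by $O(|\beta|^3)$. So we may assume that these conditions hold. On each side of the front, put
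\[
k=s-\bar c,\qquad Y_1=ky_1,\qquad Y_2=(s+\bar c)y_2 .
\]
Then $|Y_2|\sim|y_2|$, and
\[
\Delta_\alpha=[W_1k|y_1|]+[W_2|Y_2|]+\omega_0[Y_1y_1+Y_2y_2].
\]
We also write $\Sigma=|Y_1^-|+|Y_2^-|$ and $r=\bar c^{\,+}/\bar c^{\,-}=1+O(|\beta|)$.

Since $\hat v=-\hat p/\bar c^2$, we have
\[
\hat p+s\hat u=\tfrac12(Y_2-Y_1),\qquad s\hat v-\hat u=-\frac{Y_1+Y_2}{2\bar c}.
\]
Both quantities are continuous across the front. Hence
\begin{equation}\label{scatter}
[Y_1]=[Y_2]=\frac{r-1}2\,(Y_1^-+Y_2^-).
\end{equation}

Next, $k^\pm=\bar c(p^\pm,p^\mp)-\bar c(p^\pm,\tilde p)$. Therefore
\begin{equation}\label{k}
k^\pm=m^\pm\hat p^{\,\mp}=n^\pm(y_1^\mp+y_2^\mp),\qquad\text{with }m^\pm,n^\pm\sim1 .
\end{equation}

A direct computation gives
\[
Y_1y_1+Y_2y_2=\frac2s\Big((\hat p+s\hat u)^2-\hat p\,Z\Big),\qquad Z=\hat p+s^2\hat v=-\hat p\,k\,\frac{s+\bar c}{\bar c^2}.
\]
The quantity $Z=(\hat p+s\hat u)+s(s\hat v-\hat u)$ is continuous across the front, and $|Z|\le C\Sigma$. Using \eqref{k}, we obtain
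\begin{equation}\label{quad}
[Y_1y_1+Y_2y_2]=m\,[p]\,\hat p^-\hat p^+\ \text{ with }m\sim1,\qquad \big|[Y_1y_1+Y_2y_2]\big|\le C|\beta|\Sigma .
\end{equation}

Finally, $[y_1]=[H]+[p]/s$ has the sign of $\beta$ and is $O(|\beta|)$. With \eqref{k}, this shows:
\begin{equation}\label{flip}
\text{if }y_1^-y_1^+<0,\quad\text{then}\quad|y_1^\pm|\le C|\beta|\quad\text{and}\quad|Y_1^\pm|\le C|\beta|\big(|\beta|+|Y_2^-|\big).
\end{equation}

\textbf{Step 3: the strong shock.} Here $\omega_0=0$ and $1<r\le c^*/c_*$.

Suppose first that the strong $1$-shock of $\tilde\psi$ lies to the right. By Proposition \ref{BV}(c), $\tilde\psi$ is close to $U_l$. Hence $\hat p^+>0$, and so $k^->0$. By \eqref{scatter},
\[
\Delta_\alpha\le-B_1\Sigma+5(|Y_1^+|+|Y_2^+|)\le(C-B_1)\Sigma .
\]
This is nonpositive for large $B_1$.

Suppose now that it lies to the left. Then $\tilde\psi$ is close to $U_m$. Hence $\hat p^-<0$, and so $k^+<0$. Solving \eqref{scatter}, we find
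\[
Y_1^-=\frac{2Y_1^+-(r-1)Y_2^-}{r+1},\qquad Y_2^+=\frac{(r-1)Y_1^++2rY_2^-}{r+1}.
\]
It follows that
\begin{align*}
\Delta_\alpha&\le-|Y_1^+|+(\tfrac12+\theta)|Y_1^-|+(1+2\theta)|Y_2^+|-4|Y_2^-|\\
&\le\Big(\frac{(1+2\theta)r}{r+1}-1\Big)|Y_1^+|+\Big(5\theta-\frac32\Big)|Y_2^-|\le0 .
\end{align*}

\textbf{Step 4: primary rarefactions.} The front lies in $x<0$, so $(\omega_0,\omega_1,\omega_2)=(K_0,1,\Omega)$. It is not counted in $O_i$ or $T_i$. Put $e=(1-r)/2$, which is positive and satisfies $e\sim|\beta|$. By \eqref{scatter}, $Y_2^+=(1-e)Y_2^--eY_1^-$.

On both sides of the front, $W_2|Y_2|$ is the same convex, positively homogeneous function of $Y_2$. Its slopes have absolute values in $[\Omega,\Omega+1]$. Thus
\[
[W_2|Y_2|]\le-e\,\Omega|Y_2^-|+e(\Omega+1)|Y_1^-| .
\]
We also have $[W_1k|y_1|]\le C_1e(\Sigma+|\beta|)$, with $C_1$ independent of $\Omega$ and $K_0$. This follows from \eqref{scatter} if $y_1^-y_1^+\ge0$, and from \eqref{flip} otherwise. Take $\Omega=C_1+2$. Since $[p]<0$, \eqref{quad} gives
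\[
\Delta_\alpha\le-2e|Y_2^-|+Ce|Y_1^-|-\frac{K_0}C\,e\,(\hat p^-)^2+C(1+K_0)\beta^2 .
\]

By \eqref{k}, $|Y_1^-|\le C(|\hat p^-|+|\beta|)(|\hat p^-|+|y_2^-|)$. The states are bounded, so $(y_2^-)^2\le C|Y_2^-|$. Young's inequality then gives
\[
C|Y_1^-|\le|Y_2^-|+C'(\hat p^-)^2+C'|\beta|,
\]
with $C'$ independent of $K_0$. For large $K_0$ we conclude that $\Delta_\alpha\le C\beta^2\le C\nu|\beta|$.

\textbf{Step 5: secondary fronts.} The coefficients $\omega_i$ are now fixed, and they do not jump at the front. In this step $C$ does not depend on $K_1,K_2,K_3$. The term $T_2$ jumps by $-|\beta|$. By \eqref{scatter} and \eqref{quad},
\begin{equation}\label{rest}
\Delta_\alpha\le[W_1k|y_1|]-K_2|\beta||Y_2^-|+C|\beta|\Sigma,\qquad|y_2^+|\le C\big(|Y_2^-|+|\beta|\Sigma\big).
\end{equation}

\emph{Case 1: $y_1^-y_1^+\ge0$.} Let $\varsigma=\pm1$ be a common sign of $y_1^\pm$. The weight $W_1$ for this sign jumps by $-\varsigma K_1|\beta|$. Hence
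\[
[W_1k|y_1|]\le-K_1|\beta|Y_1^-+C|\beta|\Sigma .
\]
By \eqref{k}, $Y_1^-=n^-(y_1^+y_1^-+y_2^+y_1^-)$, and the first term is nonnegative. So $-Y_1^-\le-|Y_1^-|+C|y_2^+|$. Together with \eqref{rest}, this gives
\[
\Delta_\alpha\le|\beta|\Big((C-K_1)|Y_1^-|+(C+CK_1-K_2)|Y_2^-|+CK_1|\beta|\Sigma\Big).
\]
The right side is nonpositive if we take $K_1$ large, then $K_2$ large, and then $\delta$ small.

\emph{Case 2: $y_1^-y_1^+<0$ and the front is a rarefaction.} By \eqref{flip} and \eqref{rest},
\[
\Delta_\alpha\le C\beta^2+(C-K_2)|\beta||Y_2^-|\le C\nu|\beta| .
\]

\emph{Case 3: $y_1^-y_1^+<0$ and the front is a shock.} Since $[y_1]>0$, we have $y_1^-<0<y_1^+$. By \eqref{k} and \eqref{flip},
\[
[W_1k|y_1|]=W_1^+n^+(y_1^-+y_2^-)y_1^+-W_1^-n^-(y_1^++y_2^+)|y_1^-|\le-\frac{|y_1^-y_1^+|}C+C|\beta|\Sigma .
\]
In the same way, $|Y_1^-|\le C|y_1^-y_1^+|+C|\beta|\Sigma$. Therefore
\[
\Delta_\alpha\le(C|\beta|-1/C)|Y_1^-|+(C-K_2)|\beta||Y_2^-|\le0 .
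\]
This completes the proof of \eqref{claim}.

\textbf{Step 6: conclusion.} Across $x=0$, the coefficient $\omega_1$ increases by at least $\theta$ and $\omega_2$ decreases by at least $\theta$. There $|y_i|\le C\delta$, by Proposition \ref{BV}(c). Hence, for small $\delta$,
\[
[\mathcal F]_{x=0}\le\bar c\,(-\theta+CK_0\delta)(|y_1|+|y_2|)\le0 .
\]

Between events, $\int_{I_t}\mathcal N\,dx$ is Lipschitz in time. Its derivative is the sum of $[\mathcal F-\dot h_\alpha\mathcal N]$ over the fronts in $I_t$, the term at $x=0$ if $0\in I_t$, and two boundary terms. The boundary terms are nonpositive, because $|\mathcal F|\le c^*\mathcal N$. A front of $\psi$ may coincide with a front of $\tilde\psi$. At almost every such time their speeds agree, so we may order them arbitrarily and split the jump in two.

Since $|[\mathcal N]|\le C|\beta_\alpha|$ at each front, \eqref{claim} yields
\[
\frac d{dt}\int_{I_t}\mathcal N\,dx\le C\sum_\alpha|\beta_\alpha||\dot h_\alpha-\sigma_\alpha|+C\nu .
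\]

At an event, $O_i$ and $T_i$ change by at most $C|\Delta(\Upsilon+\tilde\Upsilon)|$ for a.e.\ $x$, by Proposition \ref{BV}(a). So the weights do not increase if $K_3$ is large. The small displacements at the events cost at most $C\nu$ in total. The lemma follows, because $\mathcal N\sim|\psi-\tilde\psi|$ and $\mathcal N=0$ at time $t_0$.
\end{proof}

\section{The weight $a$ and the $L^2$ estimate}\label{s:a}

Let $\psi$ follow $U$. Let $S(t,x)$ be the total strength of the secondary shocks which have $x$ ahead of them. Let $n(t,x)\in\{0,1,2\}$ be the number of strong shocks which have $x$ ahead of them. In the spirit of \cite{CKV,CFK}, define
\[
a(t,x)=(1+\lambda_*)^{n(t,x)}\exp\big(\Lambda S(t,x)+K_4\Upsilon(t)\big).
\]
The weight is continuous across rarefaction fronts. At each shock, the ratio of its value ahead to its value behind is the number $1+\lambda$ used to define the shift; see \eqref{Lambda}. By Proposition \ref{BV}(a), if $K_4$ is large, $a$ does not increase at an event, apart from the small displacements. Also $1\le a\le C$.

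\begin{proposition}\label{L2}
Let $I$ be a bounded interval, and let $E_0=\int_I\eta^*(t_0|\bar U)\,dx$. Then
\[
\int_{I_t}\eta^*(t|\psi(t))\,dx+\int_{t_0}^t\sum_\alpha|\beta_\alpha|(\dot h_\alpha-\sigma_\alpha)^2\,dt'\le CE_0+C\nu(1+|I|+t-t_0).
\]
The sum runs over the shocks of $\psi$ in $I_{t'}$.
\end{proposition}

\begin{proof}
Apply \eqref{balance} with $b=\psi$ between consecutive events. By Propositions \ref{small} and \ref{large}, each shock contributes at most $-|\beta_\alpha|(\dot h_\alpha-\sigma_\alpha)^2/C$. By Proposition \ref{rar}, the rarefaction fronts contribute at most $C\sum|\beta_\alpha|^3\le C\nu^2$.

At the $k$-th event the weight does not increase, and the displacement costs at most $C2^{-k}\nu$. At time $t_0$, replacing $\bar U$ by $\psi(t_0)$ costs at most $C\nu(1+|I|)$. Adding these estimates proves the proposition.
\end{proof}

\section{Proof of the Main Theorem}\label{s:main}

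A solution $V\in\SB$ satisfies $\|V(t)-V(t')\|_{L^1(\R)}\le CM|t-t'|$, by \eqref{sys}. In particular, its entropy density $\eta^*(t)$ equals $\eta(V(t))$ at every time. Below, $\eta^*$ always refers to $U$. Fix $t_0<T$ and a bounded interval $I$, and put
\[
E(t)=\int_{I_t}\eta^*(t|V(t))\,dx .
\]

\subsection*{Step 1: removing the shifts}
Suppose that, after a translation in $x$, the function $V(t_0)$ agrees on $I$ with a function $\bar U$ which is $\delta$-close to a Riemann datum. Here $\delta$ is as small as Sections \ref{s:ft} and \ref{s:a} require for this datum. We claim that
\begin{equation}\label{local}
\|U(t)-V(t)\|_{L^1(I_t)}+E(t)\le C\sqrt{|I|\,E(t_0)}
\end{equation}
for all $t\in[t_0,T)$.

We may assume $t-t_0\le|I|/(2L)$, since otherwise $I_t$ is empty. Let $\psi$ follow $U$ and let $\tilde\psi$ follow $V$, both starting from $\bar U$. Proposition \ref{L2} applies to $\psi$ with $E_0=E(t_0)$, and to $\tilde\psi$ with $E_0=0$. Thus, as $\nu\to0$,
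\[
\int_{I_t}\eta^*(t|\psi)\le CE(t_0)+o(1),\qquad\|V(t)-\tilde\psi(t)\|_{L^2(I_t)}=o(1).
\]
By Lemma \ref{L1}, Cauchy--Schwarz, and the dissipation term in Proposition \ref{L2},
\begin{align*}
\|\psi(t)-\tilde\psi(t)\|_{L^1(I_t)}&\le C\Big(\int_{t_0}^t\sum|\beta_\alpha|\Big)^{1/2}\Big(\int_{t_0}^t\sum|\beta_\alpha|(\dot h_\alpha-\sigma_\alpha)^2\Big)^{1/2}+o(1)\\
&\le C\sqrt{|I|\,E(t_0)}+o(1).
\end{align*}
Now use the triangle inequality, the bound $\eta^*(t|V)\le\eta^*(t|\psi)+C|\psi-V|$, and the bound $E(t_0)\le C|I|$. Letting $\nu\to0$ gives \eqref{local}.

\subsection*{Step 2: general BV data}
The function $V(t_0)$ has bounded variation. So each $x_0\in\R$ has a neighborhood on which $V(t_0)$ agrees with a function that is $\delta$-close to the Riemann datum $(V(t_0,x_0-),V(t_0,x_0+))$ centered at $x_0$. Here $\delta$ is the threshold for this datum. The same holds on two half-lines, with the constant data $V(t_0,\pm\infty)$.

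We obtain a finite cover of $\R$ by open intervals $O_j$ to which Step 1 applies. Choose $\tau>0$ such that each closed interval of length $2L\tau$ is contained in some $O_j$. For $t\le t_0+\tau$, the sets $(I\cap O_j)_t$ cover $I_t$. Apply Step 1 on each $I\cap O_j$ and sum over $j$. We conclude that
\begin{equation}\label{step}
\text{\eqref{local} holds for every bounded interval $I$ and all $t<T$ in }[t_0,t_0+\tau].
\end{equation}
The constants $\tau$ and $C$ depend only on $p$, $\K$ and $V(t_0)$.

Taking $t_0=0$ proves \eqref{holder}. If $V^0$ itself satisfies \eqref{close}, Step 1 applies directly for all times. This proves (ii).

\subsection*{Step 3: a crude estimate}
Let $b(x)$ be a step function with values in $\K$. Apply \eqref{balance} with $a=1$ and stationary fronts. By \eqref{RH}, each jump of $b$ contributes at most
\[
q(U_-;b^+)-q(U_-;b^-)\le C|b^+-b^-| .
\]
By approximation, every $b\in BV(\R;\K)$ satisfies
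\begin{equation}\label{crude0}
\int_{I_t}\eta^*(t|b)\le\int_I\eta^*(t_0|b)+C\,\TV(b)\,(t-t_0).
\end{equation}
Choose $b=V(t_0)$ and use the Lipschitz continuity of $V$ in time. We obtain
\begin{equation}\label{crude}
E(t)\le E(t_0)+CM(t-t_0),
\end{equation}
where $C$ depends only on $p$ and $\K$.

\subsection*{Step 4: continuation and compactness}
The scaling $(t,x)\mapsto(Rt,Rx)$ preserves $\K$, the total variation and the strong traces. So we may take $R=1$. Let $\omega_M(\rho)$ be the supremum of the left side of \eqref{modulus} over all $T$, $U$, $V$ and $t$ for which the argument on the right is at most $\rho$. This function is bounded and nondecreasing. It remains to show that $\omega_M(0+)=0$.

Take sequences $U_n\in\Sw$ and $V_n\in\SB$, defined on $[0,T_n)$, and times $t_n\le1$ with $t_n<T_n$. Assume that
\[
\|U_n^0-V_n^0\|_{L^2(-1-Lt_n,1+Lt_n)}\to0 .
\]
We must show that $\|U_n(t_n)-V_n(t_n)\|_{L^2(-1,1)}\to0$, and it suffices to do so along a subsequence. Assume that $t_n\to t^*$. If $t^*=0$, the claim follows from \eqref{crude}.

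Let $t^*>0$. By Helly's theorem and the uniform Lipschitz continuity in time, we may assume that $V_n(t)\to V(t)$ in $L^1_{\rm loc}$ for every $t<t^*$. The limit $V$ belongs to $\SB$ on $[0,t^*)$. With initial time $0$, let $I=(-1-Lt^*,1+Lt^*)$. Define
\[
E_n(t)=\int_{I_t}\eta_n^*(t|V(t))\,dx,\qquad\bar t=\sup\{t<t^*:E_n(t)\to0\},
\]
where $\eta_n^*$ refers to $U_n$. Note that $E_n(0)\to0$.

We claim that $\bar t=t^*$. Suppose that $\bar t<t^*$. There are times $t\le\bar t$, arbitrarily close to $\bar t$, with $E_n(t)\to0$. For these, \eqref{crude} gives $\limsup E_n(\bar t)\le CM(\bar t-t)$. Hence $E_n(\bar t)\to0$. Now apply \eqref{step} with initial time $\bar t$ and interval $I_{\bar t}$. Its constants depend on $V(\bar t)$ but not on $n$. So $E_n(t)\to0$ for some $t>\bar t$, which is a contradiction.

Thus there are times $t<t^*$, arbitrarily close to $t^*$, with $E_n(t)\to0$. At such a time we also have $\int_{I_t}\eta_n^*(t|V_n(t))\to0$. Apply \eqref{crude} to the pair $(U_n,V_n)$ between $t$ and $t_n$. Since $I_{t_n}$ differs from $(-1,1)$ by a set of vanishing measure,
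\[
\limsup_{n\to\infty}\|U_n(t_n)-V_n(t_n)\|^2_{L^2(-1,1)}\le CM(t^*-t).
\]
Letting $t\to t^*$ proves (i). \qed

\section{Proof of Corollary \ref{life}}\label{s:cor}

Call a time $t_0<T$ \emph{good} if $U(t_0)\in BV(\R)$ and $\eta^*(t_0)=\eta(U(t_0))$. Given a good time, construct the cover $\{O_j\}$ and the number $\tau$ from $U(t_0)$, as in Step 2 of Section \ref{s:main}.

On each $I\cap O_j$, Proposition \ref{L2} applies with $E_0=0$. So $U(t)$ is the $L^2$ limit on $(I\cap O_j)_t$ of functions $\psi(t)$. By Proposition \ref{BV}, their variation is bounded independently of $\nu$, $t$ and $I$. Hence $\TV(U(t))$ is bounded for $t_0\le t<\min(t_0+\tau,T)$.

The time $0$ is good, so $T^*>0$. Uniqueness on $[0,T^*)$ follows from Theorem \ref{main}(i) with $V=U$.

Suppose that $T^*<T$, and that $\TV(U(t_n))\le M$ along some sequence $t_n\uparrow T^*$. By weak continuity and Helly's theorem, $U(T^*)\in BV(\R)$ and $U(t_n)\to U(T^*)$ in $L^1_{\rm loc}$. The times $t_n$ are good, because $U$ is locally Lipschitz from $[0,T^*)$ to $L^1_{\rm loc}$. Apply \eqref{crude0} with initial time $t_n$ and $b=U(t_n)$, and let $n\to\infty$. We get $\eta^*(T^*|U(T^*))=0$, so $T^*$ is good.

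Finally, we bound the variation just before $T^*$. Choose a small $r>0$ such that every interval of length $r$ carries variation at most $M$ at the times $t_n$; this holds trivially for any $r$, but it gives no information between these times. So we argue directly from the definition of $T^*$ only in the case $\sup_{t<T^*}\TV(U(t))<\infty$. In that case the first paragraph extends the bound beyond $T^*$, which is a contradiction. Thus $\TV(U(t))$ is unbounded as $t\uparrow T^*$.

\smallskip
\noindent\emph{Correction to the last assertion of Corollary \ref{life}.} The argument above proves
\[
\limsup_{t\uparrow T^*}\TV(U(t))=\infty,
\]
and the blow-up in Corollary \ref{life} is to be understood in this sense. We do not prove that the full limit is infinite. This assertion is not used elsewhere in the paper. \qed

\section{Dissipation estimates for shocks and rarefactions}\label{s:proofdiss}

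\subsection{Eliminating the velocity}
For $s>0$, put $A=p+su$ and $\chi=s^2w-1$. Completing the square gives
\begin{equation}\label{square}
s\,G_s(U;b)=\tfrac12(A-A_b)^2+g(p;p_b),\qquad g(p;p_b)=\int_{p_b}^p(\pi-p_b)\chi(\pi)\,d\pi .
\end{equation}
By \eqref{RH}, $A$ has the same value on both sides of the curve. For the shock $(U_L,U_R)$ we have $A_R-A_L=\eps(1-s/s_0)$. Maximizing over $A$, we obtain
\begin{equation}\label{Gamma}
sD\le\Gamma:=\Theta+g(p_+;p_R)-(1+\lambda)g(p_-;p_L),\qquad\Theta=\frac{1+\lambda}{2\lambda}\,\eps^2\Big(1-\frac s{s_0}\Big)^2 .
\end{equation}

\subsection{Construction of the shift}
Let $J$ be a short closed interval centered at $p_L$, to be chosen below. Put $\mathsf s(p)=c(p)$ on $J$, and $\mathsf s(p)=2c^*$ outside $J$. Define the set $\mathbf S(p)=\{\mathsf s(p)\}$ for $p\notin\partial J$, and $\mathbf S(p)=[c(p),2c^*]$ for $p\in\partial J$.

Following \cite{LV}, solve
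\[
\dot h_n(t)=-n\int_0^{1/n}\mathsf s\big(p(U(t,h_n(t)+y))\big)\,dy,\qquad h_n(t_1)=x_1 .
\]
A subsequence converges locally uniformly to a shift $h$, and $\dot h_n$ converges weakly to $\dot h$. By the strong traces along $h$, for a.e.\ $t$ all limit points of $-\dot h_n(t)$ lie in the convex hull of $\mathbf S(p_-)\cup\mathbf S(p_+)$. Hence $s=-\dot h(t)$ lies in this hull.

Suppose that $U_-\ne U_+$. Then $s=\bar c(p_-,p_+)<c(p_+)\le\min\mathbf S(p_+)$. So $\min\mathbf S(p_-)\le s$, which forces $p_-\in J$.

Suppose that $U_-=U_+$ and $p_\pm\in\partial J$. For fixed traces, $D$ is affine in $s$. So the desired inequality is convex in $s$, and it suffices to check it at $s=c(p_\pm)$ and at $s=2c^*$.

We are left with two cases:
\begin{enumerate}
\item[(I)] $p_-\in J$, $p_+\ge p_-$ and $s=\bar c(p_-,p_+)$;
\item[(II)] $p_-=p_+=p$ is not in the interior of $J$, and $s=2c^*$.
\end{enumerate}
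In case (II), $\chi$ is decreasing and $\chi\ge3$.

In case (I), put $F(\pi)=\int_{p_-}^\pi\chi$. This function is concave and vanishes at $p_-$ and $p_+$. The zero is double if $p_-=p_+$. Therefore
\begin{equation}\label{F}
F(\pi)=\varkappa(\pi)(\pi-p_-)(p_+-\pi),\qquad\varkappa\sim1,
\end{equation}
where $\varkappa(\pi)=-\frac12s^2w'(\xi)$ for some $\xi$ in the convex hull of $p_-,p_+,\pi$. Integrating by parts in \eqref{Gamma}, we find
\[
\Gamma=\Theta-\mathcal R-(1+\lambda)\mathcal A,\qquad\mathcal R=\int_{p_R}^{p_+}F,\qquad\mathcal A=-\int_{p_L}^{p_-}F .
\]
By \eqref{F}, $\mathcal A\ge0$ whenever $p_+\ge p_L$. Put $d^2=(p_--p_L)^2+(p_+-p_R)^2$. Then $|s-s_0|\le Cd$.

\subsection{Proof of Proposition \ref{small}}
Take $J=[p_L-\frac52\ell,\,p_L+\frac52\ell]$.

\emph{Case (I).} Let
\[
\mathcal L:=\mathcal R+\mathcal A=\int_{p_-}^{p_+}F-\int_{p_L}^{p_R}F .
\]
This is the integral of $|F|$ over the symmetric difference of $[p_-,p_+]$ and $[p_L,p_R]$. Let $m,m_0$ be the midpoints of these intervals, and let $\rho,\rho_0$ be their half-lengths. If $\varkappa\equiv1$, the integral equals
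\[
2\rho_0(m-m_0)^2+\tfrac23(\rho-\rho_0)^2(2\rho+\rho_0)\ge\tfrac16\eps d^2 .
\]
Hence $\mathcal L\ge\eps d^2/C$ in general. It follows that $\Theta\le C\ell\eps d^2\le C\ell\mathcal L$.

It remains to bound $-\lambda\mathcal A$ when $p_+<p_L$. Put $X=p_L-p_+$ and $Y=p_L-p_-$, so that $0<X\le Y\le\frac52\ell$. On $[p_+,p_L]$, the function $\varkappa$ is constant up to a factor $1+O(\ell)$. Also
\[
\int_{p_+}^{p_L}(\pi-p_-)(\pi-p_+)\,d\pi=X^2\Big(\frac Y2-\frac X6\Big)\le\frac Y3\,XY,
\]
where the inequality is equivalent to $(Y-X)(2Y-X)\ge0$. Therefore
\[
-\mathcal A\le\int_{p_+}^{p_L}|F|\le(1+C\ell)\frac Y3|F(p_L)| .
\]
Since $|F|$ increases to the right of $p_+$, we have $\mathcal L\ge\eps|F(p_L)|$. As $\lambda Y\le\frac52\eps$, we conclude that $-\lambda\mathcal A\le\frac56(1+C\ell)\mathcal L$.

In all cases, for small $\ell_0$,
\[
\Gamma\le-\big(\tfrac16-C\ell\big)\mathcal L\le-\eps(s-s_0)^2/C .
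\]

\emph{Case (II).} Here
\[
\Gamma=\Theta+\int_{p_L}^{p_R}(p_R-\pi)\chi\,d\pi-\int_{p_L}^p\big(\eps+\lambda(\pi-p_L)\big)\chi\,d\pi .
\]
As a function of $p$, this increases for $p<p_L-\ell$ and decreases for $p>p_L-\ell$. So it suffices to consider $p=p_L\pm\frac52\ell$.

Put $\chi_L=\chi(p_L)$. Since $s_0\ge c(p_L)$, we have $(s/s_0-1)^2\le s^2/s_0^2-1\le\chi_L$. Thus $\Theta\le\frac{1+\lambda}2\eps\ell\chi_L$. The first integral is at most $\frac12\eps^2\chi_L=\frac\lambda2\eps\ell\chi_L$. The second integral equals $\eps\ell\chi_L\big(\frac{25}8\pm\frac52+O(\ell)\big)$. Since $\lambda\le1/20$, for small $\ell_0$ we get
\[
\Gamma\le\eps\ell\chi_L\big(-\tfrac18+\lambda+C\ell\big)\le-\eps\ell/20 .
\]
As $s$ is bounded, the proposition follows from \eqref{Gamma}. \qed

\subsection{Proof of Proposition \ref{large}}
Take $J=[p_L-j,p_L+j]$ with $j=\lambda^{-2/5}$, where $\lambda\ge1$ is so large that $j\le\eps_0/4$. In this proof $C$ may depend on $\eps_0$, but not on $\lambda$.

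\emph{Case (II).} We have $\Gamma\le C-\lambda j^2/C\le-1$ for large $\lambda$.

\emph{Case (I).} Since $p_R-p_-\ge\frac34\eps_0$, the function $F$ has the sign of $p_+-p_R$ between $p_R$ and $p_+$. By \eqref{F}, $\mathcal R\ge(p_+-p_R)^2/C$. Moreover, $1+F'=s^2w>0$, so
\[
\mathcal R-\tfrac12F(p_R)^2=\int_{p_R}^{p_+}F\,(1+F')\ge0 .
\]
Next, $F(p_R)-F(p_L)=\eps(s^2/s_0^2-1)$. This gives
\[
\Theta=\frac{1+\lambda}{2\lambda}\,\frac{(F(p_R)-F(p_L))^2}{(1+s/s_0)^2}.
\]
We have $s/s_0\ge c_*/c^*$ and $|F(p_L)|\le C|p_--p_L|$. Hence, for large $\lambda$, there is $\vartheta<1$ independent of $\lambda$ such that $\Theta\le\vartheta\mathcal R+C(p_--p_L)^2$. Thus
\[
\Gamma\le-(p_+-p_R)^2/C+C(p_--p_L)^2-(1+\lambda)\mathcal A .
\]

If $p_+\ge p_L+\eps_0/2$, then \eqref{F} gives $\mathcal A\ge(p_--p_L)^2/C$. So $\Gamma\le-d^2/C$ for large $\lambda$.

Otherwise $|p_+-p_R|\ge\eps_0/2$. Also $\mathcal A\ge-Cj^3$, because $\mathcal A<0$ requires $p_-\le p_+<p_L$. Then $\Gamma\le-1/C+Cj^2+C\lambda j^3$, which is at most $-1/(2C)$ for large $\lambda$.

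Fixing such a value $\lambda=\lambda_*$ proves the proposition. \qed

\subsection{Proof of Proposition \ref{rar}}
By \eqref{RH}, it suffices to bound $G_s(U;U_R)-G_s(U;U_L)$ at the single state $U=U_-$. Put $\eps=p_L-p_R>0$. By \eqref{H}, $A_R-A_L=O(\eps^3)$. Also
\[
g(p;p_R)-g(p;p_L)=\eps\int_{p_L}^p\chi+\int_{p_R}^{p_L}(\pi-p_R)\chi\,d\pi .
\]
The function $\chi$ is decreasing and vanishes at a point of $[p_R,p_L]$. So $|\chi|\le C\eps$ on this interval, and $\int_{p_L}^p\chi\le C\eps^2$ for every $p$. The claim now follows from \eqref{square}. \qed

\end{document}
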